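\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\IMM}{\mathrm{IMM}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\four}{\Sigma\Pi\Sigma\Pi}
\newcommand{\five}{\Sigma\Pi\Sigma\Pi\Sigma}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The Chasm at Depth Four over Small Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over every fixed finite field, we show that the depth-four complexity of multiplying $d$ matrices of dimension $n\ge d^8$ is $n^{\Theta(\sqrt d)}$. No assumption is made on homogeneity, formal degree or fan-in. The classical reduction to depth four is therefore optimal over these fields, although it can be improved in characteristic zero.

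At depth five we prove a bound of $\exp(\Omega(\sqrt{d\log n}))$. We also give one polynomial whose depth-five complexity is exponential over all small fields and polynomial over all large ones, in every characteristic.

The proof shows that all low-order derivatives of an arbitrarily long product, viewed as functions, are low-degree multiples of a single function. Approximation errors are removed by common multipliers, which we count through ranks of multiplication maps as in \cite{Pan26}.
\end{abstract}

\paragraph{AI Disclosure.} This paper was written by an AI system and has not been refereed.

\section{Introduction and main result}
Let $\Fq$ be the field with $q$ elements. Let $\IMM_{n,d}$ be the $(1,1)$ entry of the product of $d$ generic $n\times n$ matrices.

A $\four$ circuit computes $\sum_i c_i\prod_j Q_{i,j}$, where each $Q_{i,j}$ is a linear combination of \emph{bottom products}, which are monomials. In a $\five$ circuit, the bottom products are products of affine forms. The gates $\prod_jQ_{i,j}$ are the \emph{top products}. The \emph{size} is the number of gates. All fan-ins are unbounded, factors may repeat, and intermediate degrees are arbitrary. The circuit must compute its output as a formal polynomial.

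\begin{theorem}[Depth four and five]\label{thm:main}
Let $d\ge256$ and $n\ge d^8$.
\begin{enumerate}[label=(\alph*)]
\item If $q\le\sqrt d/3$, every $\four$ circuit over $\Fq$ for $\IMM_{n,d}$ has size
\[S\ge n^{\sqrt d/(384q)}.\]
\item If $32q^3\ln(2n)\le d$, every $\five$ circuit over $\Fq$ for $\IMM_{n,d}$ has size $S$ with
\[\ln S\ge\frac1{1024}\sqrt{\frac{d\ln n}{q^3}}.\]
\end{enumerate}
\end{theorem}

Cutting the product into blocks of length $\lceil\sqrt d\rceil$ gives a $\four$ circuit of size $n^{O(\sqrt d)}$ over any field. For fixed $q$, part (a) thus determines the complexity up to the constant in the exponent.

The same upper bound holds for every degree-$d$ polynomial with circuits of size $n^{O(1)}$, where $d\le n$ \cite{AV08,Koi12,Tav15}. This is the \emph{chasm at depth four}. Kumar and Saraf \cite{KS17} showed that it is optimal for \emph{homogeneous} circuits, following \cite{GKKS14,KLSS17}. In characteristic zero it is not optimal for general circuits: the construction of \cite{GKKS16} uses very long products to reach size $n^{O(d^{1/3})}$ (see \cite{ABT26}). Whether long products give any such saving at depth four over small fields remained open. Part (a) shows that they do not.

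Previously, Grigoriev, Karpinski and Razborov \cite{GK98,GR00} proved exponential bounds at depth three over fixed finite fields, and Chillara and Mukhopadhyay \cite{CM14} obtained the optimal $n^{\Omega(d)}$ at that depth. The closest work at higher depth limits the fan-in of the top products. Kumar and Saptharishi \cite{KS19} proved $2^{\Omega(\sqrt d)}$ for a polynomial in $\mathsf{VNP}$, against $\five$ circuits that are homogeneous or have top products of fan-in $O(\sqrt d)$. Armand, Behera and Tavenas \cite{ABT26} raised this fan-in to $d^{O(1)}$. They also proved superpolynomial bounds at depth four for fan-in $2^{O(d^\lambda\log d)}$ with $\lambda<1/3$.

Without fan-in limits, superpolynomial bounds hold at every constant depth over every field \cite{LST21,For24}, using degrees $d=O(\log n)$. Over $\mathbb F_2$, exponential bounds follow from Boolean circuit lower bounds \cite{Raz87,Smo87}. In characteristic zero, the homogeneous depth-five complexity of $\IMM_{n,n}$ is $n^{\Theta(\sqrt n)}$ \cite{OAI26}.

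Our second result shows that at depth five the size of the field matters, even within one characteristic.

\begin{theorem}[Field size]\label{thm:fields}
For every large $m$ there is an explicit multilinear polynomial $T_m$, with coefficients $0$ and $1$, degree $m(m+1)$ and $O(m^8)$ variables, such that:
\begin{enumerate}[label=(\alph*)]
\item over every field with more than $m^3$ elements, $T_m$ has a $\five$ formula of size $O(m^{11})$;
\item over every field with $q\le m^{1/4}$ elements, every $\five$ circuit for $T_m$ has size at least $\exp(m/(1200q^3))$.
\end{enumerate}
\end{theorem}

\begin{remark}[Scope]
For fixed $q$, Theorem~\ref{thm:main}(b) is a factor $O(\sqrt{\log n})$ below the upper bound in the exponent. We do not close this gap, and we prove nothing at depth six or more.
\end{remark}

\paragraph{Proof overview.}
We use shifted partial derivatives \cite{Kay12}, evaluated as functions on $\Fq^N$ as in \cite{KS19}. Let $\V_K$ be the functions of degree at most $K$. We measure the dimension spanned by the products $v\cdot\partial_If$, where $v\in\V_K$ and $I$ ranges over a family of $k$-sets of variables.

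For a product $T=Q_1\cdots Q_r$, the usual estimate pays for the choice of the $k$ differentiated factors. It is useless when $r$ is large. We instead divide by $T$. Over $\Fq$, the reciprocal of a low-degree function again has low degree, once its zeros are patched. All derivatives of order $k$ then lie in $\sigma\cdot\V_D$ for one function $\sigma$, where $D$ does not depend on $r$. We know nothing about $\sigma$, but multiplying by it cannot increase dimension.

This needs the factors $Q_j$ and their derivatives to have low degree. At depth four a random restriction arranges that. At depth five it holds only outside an error set, which is too large to handle by counting its points.

Here we use the idea behind Pang's degree--size relation for resolution over polynomials \cite{Pan26}, which builds on Braun's common multiplier \cite{Bra26}. Each error has a witness function. One bounds the rank of multiplication by each witness, and adds the ranks to find a multiplier that annihilates them all. In our setting the shifts $v$ are the multipliers, and we need almost all of $\V_K$ to qualify. Our witnesses are explicit, so their ranks can be bounded directly, without the rank-retention lemmas of \cite{Pan26}.

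\smallskip
Section~\ref{sec:prelim} defines the measure, and Section~\ref{sec:tool} treats long products. Section~\ref{sec:approx} bounds the measure of a circuit, and Section~\ref{sec:hard} that of the hard polynomial. Section~\ref{sec:bounds} proves Theorem~\ref{thm:main}. Section~\ref{sec:apps} contains Theorem~\ref{thm:fields} and two further consequences.

\section{Preliminaries}\label{sec:prelim}
Fix variables $u_1,\dots,u_N$, and let $R$ be the ring of functions $\Fq^N\to\Fq$. Let $\V_K\subseteq R$ consist of the functions given by polynomials of degree at most $K$. An \emph{exponent vector} is an $\alpha\in\{0,\dots,q-1\}^N$, and $|\alpha|=\sum_i\alpha_i$. We use the following standard properties.

\begin{fact}\label{fact:functions}
The monomials $u^\alpha$ with $|\alpha|\le K$ form a basis of $\V_K$. Invertible affine changes of coordinates preserve $\V_K$. Any polynomial in $\tau$ linear forms defines a function in $\V_{(q-1)\tau}$.
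\end{fact}

We average over $K$ instead of fixing it. For $0<z<1$ put $Z=1+z+\dots+z^{q-1}$, and define
\[
 \av{a_K}=\frac{1-z}{Z^N}\sum_{K\ge0}a_Kz^K .
\]
Let $\mu_z$ be the distribution on exponent vectors with $\mu_z(\alpha)=z^{|\alpha|}/Z^N$. Its coordinates are independent.

\begin{fact}\label{fact:average}
If $a_K=\sum_{j\le K}c_j$, then $\av{a_K}=Z^{-N}\sum_jc_jz^j$. Consequently, for every set $\mathcal X$ of exponent vectors and every integer $D\ge0$,
\[
 \bigl\langle\#\{\alpha\in\mathcal X:|\alpha|\le K\}\bigr\rangle=\mu_z(\mathcal X),
 \qquad \av{\dim\V_{K+D}}\le z^{-D}.
\]
\end{fact}
\begin{proof}
The first statement follows from $(1-z)\sum_{K\ge j}z^K=z^j$, and the second is a special case. In particular $\av{\dim\V_K}=1$. Shifting the summation index gives the inequality.
\end{proof}

For a set $I$ of variables, let $\partial_I$ be the formal derivative taken once in each variable of $I$. In every characteristic,
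\begin{equation}\label{eq:leibniz}
 \partial_I(Q_1\cdots Q_r)=\sum_{\varphi:I\to[r]}\ \prod_{j=1}^r\partial_{\varphi^{-1}(j)}Q_j .
\end{equation}
Fix $k\ge1$ and a family $\I$ of $k$-sets of variables. For a polynomial $f$, define
\[
 \Gamma_K(f)=\dim\Span\{v\cdot\partial_If:\ v\in\V_K,\ I\in\I\},
 \qquad \Gamma(f)=\av{\Gamma_K(f)}.
\]
Derivatives are taken formally, and the span is then taken in $R$.

\section{Algebraic tool: long products}\label{sec:tool}
The next lemma is a form of logarithmic differentiation, a device used for depth-four identity testing in \cite{DDS21}. Its point is that the conclusion does not involve the number of factors.

\begin{lemma}[One function per product]\label{lem:product}
Let $T=Q_1\cdots Q_r$, let $E\subseteq\Fq^N$, and let $h\ge0$ be an integer. Suppose that for every $j$ and every set $J$ of at most $k$ variables, $\partial_JQ_j$ agrees outside $E$ with a member of $\V_h$. Then there is one function $\sigma\in R$ such that, for every $k$-set $I$, the derivative $\partial_IT$ agrees outside $E$ with a member of
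\[\sigma\cdot\V_{3(q-1)kh}.\]
\end{lemma}

\begin{proof}
Choose $P_{j,J}\in\V_h$ agreeing with $\partial_JQ_j$ outside $E$, and write $P_j=P_{j,\varnothing}$. Put
\[
 \zeta_j=1-P_j^{q-1},\qquad w_j=P_j+\zeta_j .
\]
The function $\zeta_j$ indicates the zeros of $P_j$, so $w_j$ never vanishes. Checking the cases $P_j=0$ and $P_j\ne0$ gives
\begin{equation}\label{eq:unit}
 P_j=w_j(1-\zeta_j),\qquad w_j^{-1}=P_j^{2q-3}+\zeta_j\in\V_{(2q-3)h}.
\end{equation}
Let $\chi$ indicate the points at which at most $k$ of the $\zeta_j$ equal $1$. We take
\[\sigma=\chi\prod_{j=1}^rw_j .\]

Fix $\varphi:I\to[r]$ with image $B$, so $|B|\le k$. By \eqref{eq:unit}, the corresponding term of \eqref{eq:leibniz} agrees outside $E$ with
\begin{equation}\label{eq:term}
 \prod_{j=1}^rw_j\ \cdot\ \prod_{j\in B}\bigl(P_{j,\varphi^{-1}(j)}\,w_j^{-1}\bigr)\ \cdot\ \prod_{j\notin B}(1-\zeta_j).
\end{equation}
The middle product lies in $\V_{(2q-2)kh}$. For the last product, we claim that
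\begin{equation}\label{eq:truncate}
 \prod_{j\notin B}(1-\zeta_j)=\chi\cdot\sum_{\substack{C\subseteq[r]\setminus B\\|C|\le k}}(-1)^{|C|}\prod_{j\in C}\zeta_j .
\end{equation}
Where $\chi=0$, some $j\notin B$ has $\zeta_j=1$, and both sides vanish. Where $\chi=1$, expand the left side. Every term with $|C|>k$ is zero, which proves the claim.

The sum in \eqref{eq:truncate} lies in $\V_{(q-1)kh}$. Hence \eqref{eq:term} lies in $\sigma\cdot\V_{3(q-1)kh}$. This is a linear space independent of $\varphi$ and $I$, so we may sum over $\varphi$.
\end{proof}

The \emph{support} of a monomial is its number of distinct variables.

\begin{corollary}[Bounded support]\label{cor:support}
If $f$ has a $\four$ circuit with $s$ top products and all bottom products of support at most $\tau$, then
\[\Gamma(f)\le s\,z^{-3(q-1)^2k\tau}.\]
\end{corollary}
\begin{proof}
Differentiation does not increase support. By Fact~\ref{fact:functions}, Lemma~\ref{lem:product} applies to each top product with $E=\varnothing$ and $h=(q-1)\tau$. Thus $\Gamma_K(f)\le s\dim\V_{K+3(q-1)^2k\tau}$. Now use Fact~\ref{fact:average}.
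\end{proof}

\section{Approximating a circuit}\label{sec:approx}
We turn to depth five, splitting the bottom products by rank as in \cite{GK98,GR00,KS19}. Fix an integer $\tau\ge1$. A product $G$ of affine forms has \emph{low rank} if the linear parts of its factors span a space of dimension at most $\tau$. Otherwise it has \emph{high rank}.

For each $G$ of high rank, choose factors $\lambda_1,\dots,\lambda_\tau$ with independent linear parts. Its \emph{error set} is
\[
 E_G=\{x\in\Fq^N:\ \text{at most $k$ of }\lambda_1(x),\dots,\lambda_\tau(x)\text{ are zero}\}.
\]
Its \emph{error witness} $\varepsilon_G\in R$ is the indicator of $E_G$.

\begin{lemma}\label{lem:bottom}
Let $|J|\le k$. If $G$ has low rank, then $\partial_JG\in\V_{(q-1)\tau}$ as a function. If $G$ has high rank, then $\partial_JG$ vanishes outside $E_G$.
\end{lemma}
\begin{proof}
A product of low rank is a polynomial in $\tau$ linear forms. By the chain rule, so are its derivatives, and Fact~\ref{fact:functions} applies. For high rank, at least $k+1$ factors vanish at each point outside $E_G$. Every term of \eqref{eq:leibniz} leaves one of them undifferentiated.
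\end{proof}

Let $c_G(K)$ be the rank of the map $v\mapsto v\varepsilon_G$ on $\V_K$. Put $\pi=z^{q-1}/Z$.

\begin{lemma}[Rank of an error]\label{lem:rank}
Every $G$ of high rank satisfies $\av{c_G(K)}\le2^ke^{-\pi\tau/2}$.
\end{lemma}
\begin{proof}
By an affine change of coordinates we may assume $\lambda_i=u_i$ for $i\le\tau$. In each basis monomial $u^\alpha$, replace every factor $u_i^{q-1}$ by $1-u_i^{q-1}$, and call the result $\phi_\alpha$. It equals $\pm u^\alpha$ plus terms of lower degree. So the $\phi_\alpha$ with $|\alpha|\le K$ form a basis of $\V_K$.

Let $Y(\alpha)$ count the $i\le\tau$ with $\alpha_i=q-1$. The function $\phi_\alpha$ is nonzero only where all these coordinates vanish. Thus $\phi_\alpha\varepsilon_G=0$ whenever $Y(\alpha)>k$, and
\[c_G(K)\le\#\{\alpha:\ |\alpha|\le K,\ Y(\alpha)\le k\}.\]
Under $\mu_z$, the variable $Y$ is binomial with parameters $\tau$ and $\pi$. Fact~\ref{fact:average} and Markov's inequality give
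\[\av{c_G(K)}\le\Pr[Y\le k]\le2^k\,\mathbb E\,2^{-Y}=2^k(1-\pi/2)^\tau\le 2^ke^{-\pi\tau/2}.\qedhere\]
\end{proof}

\begin{theorem}[Common multipliers]\label{thm:common}
Suppose $f$ has a $\five$ circuit with $s_1$ top products and $s_2$ bottom products. Then
\[
 \Gamma(f)\le s_1\,z^{-3(q-1)^2k\tau}+s_2\,|\I|\,2^ke^{-\pi\tau/2}.
\]
\end{theorem}
\begin{proof}
Let $E$ be the union of the error sets, and put $D=3(q-1)^2k\tau$. By Lemma~\ref{lem:bottom}, each top product satisfies the hypothesis of Lemma~\ref{lem:product} with $h=(q-1)\tau$. So there are functions $\sigma_1,\dots,\sigma_{s_1}$ such that every $\partial_If$, $I\in\I$, agrees outside $E$ with a member of $\sum_i\sigma_i\V_D$.

Define the space of common multipliers
\[
 W_K=\{v\in\V_K:\ v\varepsilon_G=0\text{ for all bottom products $G$ of high rank}\}.
\]
Its codimension in $\V_K$ is at most $\sum_Gc_G(K)$. Every $v\in W_K$ vanishes on $E$, so multiplying by $v$ makes the approximation exact:
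\[v\cdot\partial_If\in\sum_i\sigma_i\V_{K+D}.\]
Each basis vector of a complement of $W_K$ in $\V_K$ contributes at most $|\I|$ further dimensions. Therefore
\[\Gamma_K(f)\le s_1\dim\V_{K+D}+|\I|\sum_Gc_G(K).\]
Average over $K$, using Fact~\ref{fact:average} and Lemma~\ref{lem:rank}.
\end{proof}

\section{The hard polynomial}\label{sec:hard}
Let $e_m$ be the elementary symmetric polynomial of degree $m\ge1$. Take variables $y_{t,a}$ and disjoint blocks $X_{t,a}$ of $b$ further variables each, for $t\in[k]$ and $a\in[M]$. Define
\begin{equation}\label{eq:hard}
 f_{k,M,m,b}=\prod_{t=1}^k\ \sum_{a=1}^M y_{t,a}\,e_m(X_{t,a}).
\end{equation}
Let $\I$ consist of the $M^k$ sets $\{y_{1,a_1},\dots,y_{k,a_k}\}$. The corresponding derivatives are
\[G_{\mathbf a}=\prod_{t=1}^ke_m(X_{t,a_t}),\qquad \mathbf a\in[M]^k.\]

From now on we assume
\begin{equation}\label{eq:standing}
 \Lambda\ge16,\qquad b\ge32q^2m^2,\qquad M\ge2b\Lambda,\qquad z=\Lambda^{-1/m}.
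\end{equation}
Since $2^{-x}\le1-x/2$ on $[0,1]$, we have $1-z\ge1/(2m)$.

We will show that the $G_{\mathbf a}$ raise the degree by the full amount $km$ on a large space of multipliers. As in Smolensky's argument \cite{Smo87}, this is a dimension count near the middle degree. For a graded space $U$, write $H_U=\sum_jz^j\dim U_j$. We need one published result.

\begin{fact}[Wilson \cite{Wil90}]\label{fact:wilson}
Let $i\le\min\{j,\nu-j\}$. In characteristic $p$, the inclusion matrix of $i$-subsets against $j$-subsets of a $\nu$-set has rank
\[\sum_s\left(\binom\nu s-\binom\nu{s-1}\right),\]
where $s$ ranges over those $0\le s\le i$ for which $p\nmid\binom{j-s}{i-s}$, and $\binom\nu{-1}=0$.
\end{fact}

All summands are nonnegative, and $s=i$ always occurs. So if $j=i+m$ and $\nu-2i\ge m$, with $\nu\le b$, the rank is at least
\begin{equation}\label{eq:wilson}
 \binom\nu i\frac{\nu-2i+1}{\nu-i+1}\ \ge\ \frac1b\binom\nu i .
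\end{equation}

\begin{lemma}[One block]\label{lem:block}
Let $B=\Fq[x_1,\dots,x_b]/(x_1^q,\dots,x_b^q)$. Then
\[\rho:=\frac{H_{e_mB}}{H_B}\ge\frac1{2b\Lambda}.\]
\end{lemma}
\begin{proof}
Write each exponent vector as $\alpha=2\beta+\gamma$ with $\gamma\in\{0,1\}^b$. Let
\[U(\beta)=\{l:\ 2\beta_l+1\le q-1\}.\]
For fixed $\beta$, the possible $\gamma$ are exactly the indicators of subsets of $U(\beta)$.

Consider a monomial of $e_m$ multiplied by $x^\alpha$. If it uses only variables $l\in U(\beta)$ with $\gamma_l=0$, the product has the same $\beta$, and $\gamma$ gains $m$ elements. Otherwise the product is zero or has larger $|\beta|$. Hence multiplication by $e_m$, in each degree, is block triangular with respect to $\beta$. Its diagonal blocks are the inclusion matrices of $i$-subsets against $(i+m)$-subsets of $U(\beta)$, where $i=|\gamma|$.

The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks. Put $\nu=|U(\beta)|$. By \eqref{eq:wilson},
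\[
 H_{e_mB}\ge\frac{z^m}b\sum_{\beta}\ \sum_{i:\ \nu-2i\ge m}\binom\nu i z^{2|\beta|+i}
 =\frac{z^m}b\,H_B\cdot\Pr_{\alpha\sim\mu_z}[\nu-2i\ge m].
\]
Since $z^m=1/\Lambda$, it remains to show that this probability is at least $1/2$.

We have $\nu-2i=\sum_l\xi_l$, where $\xi_l$ is $-1$ if $\alpha_l$ is odd, $+1$ if $\alpha_l$ is even and at most $q-2$, and $0$ otherwise. These variables are independent. Pairing each exponent $2c\le q-2$ with $2c+1$ shows that their common mean $\theta$ satisfies
\[\theta\ge\frac{1-z}Z\ge\frac1{2qm}.\]
By \eqref{eq:standing}, $b\theta\ge2m$. Chebyshev's inequality now gives
\[\Pr[\nu-2i<m]\le\frac b{(b\theta/2)^2}\le\frac{16q^2m^2}b\le\frac12.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:hard}
Under \eqref{eq:standing}, $\Gamma(f_{k,M,m,b})\ge(\Lambda/2)^k$.
\end{proposition}
\begin{proof}
Write $f=f_{k,M,m,b}$, and let $u_1,\dots,u_N$ be all its variables. Let $A=\Fq[u]/(u_1^q,\dots,u_N^q)$, so $H_A=Z^N$. Let $\mathfrak a\subseteq A$ be the ideal generated by the $G_{\mathbf a}$.

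Suppose $|\alpha|=j$. The function $u^\alpha G_{\mathbf a}$ is reduced to the basis of Fact~\ref{fact:functions} by the rule $u_l^q=u_l$, which lowers degree. So its part of degree $j+km$ is exactly the product $u^\alpha G_{\mathbf a}$ computed in $A$, and it has no part of higher degree.

For each $j\le K$, choose such products forming a basis of $\mathfrak a_{j+km}$. The corresponding functions are linearly independent, as one sees from the largest $j$ occurring in a relation. Thus $\Gamma_K(f)\ge\sum_{j\le K}\dim\mathfrak a_{j+km}$. The ideal has no elements of degree below $km$, so Fact~\ref{fact:average} yields
\begin{equation}\label{eq:ideal}
 \Gamma(f)\ge z^{-km}\frac{H_{\mathfrak a}}{H_A}=\Lambda^k\frac{H_{\mathfrak a}}{H_A}.
\end{equation}

Let $A_t$ be the subalgebra generated by $X_{t,1},\dots,X_{t,M}$. Let $\mathfrak a_t$ be its ideal generated by the $M$ polynomials $e_m(X_{t,a})$. The blocks are disjoint, so $A_t/\mathfrak a_t\cong(B/e_mB)^{\otimes M}$. By Lemma~\ref{lem:block} and \eqref{eq:standing},
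\[\frac{H_{\mathfrak a_t}}{H_{A_t}}=1-(1-\rho)^M\ge1-e^{-1}>\frac12.\]
Finally, $\mathfrak a$ is the tensor product of $\mathfrak a_1,\dots,\mathfrak a_k$ and the subalgebra generated by the $y$-variables. Hence $H_{\mathfrak a}/H_A\ge2^{-k}$, and \eqref{eq:ideal} finishes the proof.
\end{proof}

\section{The lower bounds}\label{sec:bounds}
We first compare the two estimates for $\Gamma$.

\begin{proposition}\label{prop:compare}
Assume \eqref{eq:standing}, and let $f=f_{k,M,m,b}$.
\begin{enumerate}[label=(\alph*)]
\item If $m\ge6q^2\tau$, every $\four$ circuit for $f$ with bottom support at most $\tau$ has at least $\Lambda^{k/4}$ top products.
\item If $m\ge30q^3k\ln(2M)$, every $\five$ circuit for $f$ has size at least $\Lambda^{k/4}$.
\end{enumerate}
\end{proposition}
\begin{proof}
When $m\ge6q^2\tau$, we have $z^{-3(q-1)^2k\tau}\le\Lambda^{k/2}$. Corollary~\ref{cor:support} and Proposition~\ref{prop:hard} then give $s\ge(\sqrt\Lambda/2)^k$. This is at least $\Lambda^{k/4}$ because $\Lambda\ge16$, proving (a).

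For (b), take $\tau=\lceil4qk\ln(2M)\rceil\le5qk\ln(2M)$, so again $m\ge6q^2\tau$. Also $m\ge q\log_2\Lambda$. Thus $z^{q-1}\ge1/2$ and $\pi\ge1/(2q)$, and so
\[|\I|\,2^ke^{-\pi\tau/2}\le(2M)^ke^{-\tau/(4q)}\le1.\]
Theorem~\ref{thm:common} gives $(\Lambda/2)^k\le s_1\Lambda^{k/2}+s_2$. Hence $s_1+s_2\ge\Lambda^{k/4}$.
\end{proof}

For a polynomial $f$, let $f^{(L)}$ be obtained by replacing each variable $u$ by a sum $u^{(1)}+\dots+u^{(L)}$ of new variables. A \emph{projection} substitutes variables or constants for variables. It preserves both circuit classes and does not increase size or bottom support.

\begin{lemma}[Embedding]\label{lem:embed}
Let $d\ge256$, $n\ge d^8$, $k\ge1$, $m\ge6q^2$ and $k(m+2)\le d$. Put
\[\Lambda=\lfloor n^{1/8}/9\rfloor,\qquad b=32q^2m^2,\qquad M=2b\Lambda.\]
Then \eqref{eq:standing} holds, $\Lambda\ge n^{1/16}$ and $M\le n$. For every $L\le\Lambda$, the polynomial $f_{k,M,m,b}^{(L)}$ is a projection of $\IMM_{n,d}$.
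\end{lemma}
\begin{proof}
Since $n^{1/8}\ge256$, we have $\Lambda\ge n^{1/8}/16\ge n^{1/16}\ge16$. Since $6q^2\le m\le d$, we have $b\le6d^3$. Therefore
\[MbL\le2b^2\Lambda^2\le72\,d^6n^{1/4}/81\le n.\]

It suffices to give a layered branching program of width at most $MbL$ and length $k(m+2)$; the remaining matrices can be set to the identity. We join $k$ programs in series, one for each factor of \eqref{eq:hard}. Write $X_{t,a}=\{x_{t,a,1},\dots,x_{t,a,b}\}$.

In the $t$th program, the source has an edge labelled $y_{t,a}^{(l)}$ to a node $(a,0,l)$, for each $a\in[M]$ and $l\in[L]$. Each of the next $m$ layers has nodes $(a,i,l)$ with $i\in[b]$. Such a node receives an edge labelled $x_{t,a,i}^{(l)}$ from every node $(a,i',l')$ of the preceding layer with $i'<i$. The last of these layers is joined to the sink by edges labelled $1$. A path chooses $a$, an increasing sequence of $m$ indices, and one copy of each chosen variable. So this program computes the $t$th factor.
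\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Take $k=\lfloor\sqrt d/(3q)\rfloor\ge1$ and $m=6q^2k$. Then $k(m+2)\le7q^2k^2\le d$, so Lemma~\ref{lem:embed} applies. Write $f=f_{k,M,m,b}$. Suppose $\IMM_{n,d}$ has a $\four$ circuit of size $S<\Lambda^{k/4}$. Then so does $f^{(\Lambda)}$.

We apply a random restriction, as in \cite{KLSS17,KS17}. For each variable of $f$, keep one of its $\Lambda$ copies uniformly and independently, and set the other copies to zero. The circuit then computes $f$, up to renaming. A monomial containing two different copies of one variable becomes zero. Any other monomial of support greater than $k$ survives with probability less than $\Lambda^{-k}$.

Since $S<\Lambda^k$, some restriction removes all bottom products of support greater than $k$. This contradicts Proposition~\ref{prop:compare}(a) with $\tau=k$. Hence $S\ge\Lambda^{k/4}\ge n^{k/64}$, and $k\ge\sqrt d/(6q)$.

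(b) Take
\[
 k=\left\lfloor\sqrt{\frac d{32q^3\ln(2n)}}\right\rfloor\ge1,\qquad m=\lceil30q^3k\ln(2n)\rceil .
\]
Then $m\ge6q^2$ and $k(m+2)\le32q^3k^2\ln(2n)\le d$. Apply Lemma~\ref{lem:embed} with $L=1$. As $M\le n$, Proposition~\ref{prop:compare}(b) gives $S\ge n^{k/64}$. Finally, $\ln(2n)\le2\ln n$ implies $k\ge\frac1{16}\sqrt{d/(q^3\ln n)}$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Different fields}
Define $T_m=f_{m,\,2m^4,\,m,\,m^3}$. Thus $k=m$, $M=2m^4$ and $b=m^3$, and the definition does not depend on the field.

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
(a) We use Ben-Or's interpolation formula (see \cite{NW97}). Choose distinct field elements $\omega_0,\dots,\omega_b$. The coefficient of $\omega^m$ in $\prod_{i=1}^b(1+\omega x_i)$ is $e_m(x)$. So there are constants $c_0,\dots,c_b$ with
\[
 T_m=\prod_{t=1}^m\ \sum_{a=1}^M\sum_{j=0}^b c_j\,y_{t,a}\prod_{x\in X_{t,a}}(1+\omega_jx).
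\]
This is a $\five$ formula with one top product and size $O(mMb^2)=O(m^{11})$.

(b) Take $\Lambda=m$. For large $m$ and $q\le m^{1/4}$, condition \eqref{eq:standing} holds and $\ln(2M)\le5\ln m$. Let
\[k'=\left\lfloor\frac m{150q^3\ln m}\right\rfloor,\]
which is at least $1$ for large $m$. Any factor of \eqref{eq:hard} can be made equal to $1$: set $y_{t,1}$ and $m$ variables of $X_{t,1}$ to $1$, and its other variables to $0$. Hence $f_{k',M,m,b}$ is a projection of $T_m$. Proposition~\ref{prop:compare}(b) gives size at least $m^{k'/4}\ge\exp(m/(1200q^3))$.
\end{proof}

In particular, for fixed $q$, passing from $\Fq$ to an extension of degree $O(\log m)$ lowers the depth-five complexity of $T_m$ from $2^{\Omega(m)}$ to $m^{O(1)}$. No extension of constant degree does so. For $q=2$, a separation of this kind already follows from Ben-Or's formula and \cite{Raz87}.

\subsection{Bottom fan-in}
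Theorem~\ref{thm:main}(a) is one point on a trade-off that is tight throughout.

\begin{corollary}\label{cor:tradeoff}
Let $d\ge256$, $n\ge d^8$ and $1\le\tau\le d/(7q^2)$. Every $\four$ circuit over $\Fq$ for $\IMM_{n,d}$ with bottom support at most $\tau$ has at least $n^{d/(896q^2\tau)}$ top products.
\end{corollary}
\begin{proof}
Take $m=6q^2\tau$ and $k=\lfloor d/(7q^2\tau)\rfloor\ge d/(14q^2\tau)$. Then $k(m+2)\le d$. Lemma~\ref{lem:embed} with $L=1$ and Proposition~\ref{prop:compare}(a) give the bound $n^{k/64}$.
\end{proof}

Cutting the matrices into blocks of length $\tau$ achieves $n^{\lceil d/\tau\rceil}$ top products. For fixed $q$, the optimum is therefore $n^{\Theta(d/\tau)}$. The case $\tau=1$ recovers the depth-three exponent of \cite{CM14}.

\subsection{Depth reduction}
\begin{corollary}\label{cor:reduction}
Fix $0<\varepsilon<1/2$. If $\IMM_{d^8,d}$ has $\four$ circuits of size $d^{O(d^{1/2-\varepsilon})}$ over fields with $q=q(d)$ elements, then $q=\Omega(d^\varepsilon)$.
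\end{corollary}
\begin{proof}
Either $q>\sqrt d/3$, or Theorem~\ref{thm:main}(a) gives $\sqrt d/q=O(d^{1/2-\varepsilon})$.
\end{proof}

Since $\IMM_{d^8,d}$ has polynomial-size circuits, any general reduction to depth four that lowers the power of $d$ in the exponent needs a field of size polynomial in $d$.

\section{Conclusions}
Over a fixed finite field, unrestricted depth-four lower bounds now match the depth reduction of \cite{Tav15}. A bound of $N^{\omega(\sqrt d)}$ for a family in $\mathsf{VNP}$, with $N$ variables and degree $d\le N$, would separate $\mathsf{VP}$ from $\mathsf{VNP}$ over that field.

\paragraph{Open problems.}
Does $\IMM_{n,d}$ need size $n^{\Omega(\sqrt d)}$ at depth five when $n=d^{O(1)}$? Our loss comes from Lemma~\ref{lem:rank}, where each independent factor reduces the rank by only a constant factor.

Does the separation in Theorem~\ref{thm:fields} persist at every constant depth for $q>2$? The function $\sigma$ of Lemma~\ref{lem:product} is harmless at a top product, but we cannot control it once it feeds into another product.

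\end{document}
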